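# KPZ scaling limit for the half-space log-gamma polymer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the half-space log-gamma polymer in the critical and supercritical regimes of its boundary parameter. Barraquand, Corwin and Das proved that its free energy process is tight under KPZ scaling. We prove that it converges to the half-space Airy process. More generally, as a function of both endpoints, the free energy converges uniformly on compact sets to the half-space directed landscape of Dauvergne and Zhang.

The only Fredholm Pfaffian formula we use for the polymer, due to Imamura, Mucciconi and Sasamoto, concerns paths with both endpoints on the boundary. Our main technical result shows that such boundary statistics, with finitely many perturbed parameters, determine the limit away from the boundary.

## 1. Introduction

### 1.1. The model and the main results

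Given parameters $\alpha$ and $\theta_i$, attach independent weights to $\{(i,j)\in\mathbb Z^2:j\le i\}$, with
$$W_{i,j}\sim\mathrm{Gamma}^{-1}(\theta_i+\theta_j)\quad(j<i),\qquad W_{j,j}\sim\mathrm{Gamma}^{-1}(\alpha+\theta_j).\tag{1.1}$$
Let $Z(p;q)$ be the sum of $\prod_{v\in\pi}W_v$ over up-right paths $\pi$ from $p$ to $q$ in this half-space, endpoints included. Unless stated otherwise, all $\theta_i$ equal a fixed $\theta>0$. With $\Psi$ the digamma function, set
$$\kappa=(-\Psi''(\theta))^{1/3},\qquad \sigma=\kappa N^{1/3},\qquad \ell=2\sigma^2/\Psi'(\theta).$$
We assume throughout that $\alpha=\alpha_N>-\theta$ is bounded and that
$$\sigma\alpha_N\longrightarrow\mu\in(-\infty,\infty].\tag{1.2}$$
This covers the critical regime ($\mu$ finite), the supercritical regime ($\alpha>0$ fixed), and everything between them. In these two regimes, [BCD23, Theorem 1.1] proves tightness of the linearly interpolated process
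$$\mathcal F_N(s)=N^{-1/3}\Big[\log Z\big((1,1);(N+sN^{2/3},N-sN^{2/3})\big)+2N\Psi(\theta)\Big].$$

Let $\mathcal L^\rho$, for $\rho\in[-\infty,\infty)$, be the half-space directed landscape of [DZ26]. It is a random continuous function on $\mathbb H^2_\uparrow=\{(x,s;y,t):x,y\ge0,\ s<t\}$.

**Theorem 1.1.** *Assume (1.2) and fix $r>0$. Then $\mathcal F_N$ converges in law in $C[0,r]$ to*
$$s\mapsto\kappa\,\mathcal L^{-\mu}\big(0,0;\,\Psi'(\theta)\kappa^{-2}s,\,1\big).$$

The limit is the half-space Airy process minus a parabola, whose finite-dimensional distributions are the Fredholm Pfaffians of [SI04, BBCS18]. To our knowledge, even the convergence of $\mathcal F_N(s)$ at a single $s>0$ was open.

Theorem 1.1 is a marginal of the full scaling limit. Define
$$H_N(p;q)=\sigma^{-1}\big[\log Z(p;q)+(|q-p|_1+1)\Psi(\theta)\big],\qquad \hat p=\Big(\frac{i-j}{\ell},\frac{i+j}{2N}\Big)\ \text{ for }p=(i,j).$$

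**Theorem 1.2.** *Assume (1.2). There is a coupling in which almost surely, for every compact $K\subset\mathbb H^2_\uparrow$,*
$$\max\big\{|H_N(p;q)-\mathcal L^{-\mu}(\hat p;\hat q)|:(\hat p;\hat q)\in K\big\}\longrightarrow0 .$$

Both theorems are proved in Section 4. We do not treat the lower curves of the line ensemble of [BCD23].

### 1.2. Boundary statistics

For $a,v\in\mathbb R^k$, let $B_1,\dots,B_k$ be independent Brownian motions of variance $2$ with drifts $-2a_1,\dots,-2a_k$. Define
$$X_a^v(x)=\max_{1\le j\le k}\ \max_{0=x_{j-1}\le x_j\le\dots\le x_k=x}\Big[v_j+\sum_{i=j}^k\big(B_i(x_i)-B_i(x_{i-1})\big)\Big],\qquad P_a=X_a^0 .$$

Fix $\mu\in\mathbb R$. On the *corner* $\{1\le j\le i\le k\}$, place independent exponential variables with rates $a_i+a_j$ for $j<i$ and $a_j+\mu$ for $j=i$. Let $v_j$ be the last passage value from $(1,1)$ to $(k,j)$ in the corner. We write $F_a$ for $X_a^v$ with this random $v$, taken independent of the $B_i$. This is the scaling limit of $k$ perturbed rows of the polymer.

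**Theorem 1.3.** *Fix $\mu,A_0,D\in\mathbb R$. Let $h,h':[0,\infty)\to[-\infty,\infty)$ be random upper semicontinuous functions with $\sup_x(h(x)-Dx)<\infty$ almost surely, and likewise for $h'$. Suppose that*
$$\sup(F_a+h)\overset{(d)}{=}\sup(F_a+h')$$
*for all $k\ge1$ and all $a_1,\dots,a_k>\max(A_0,|\mu|)$, with $F_a$ independent of $h$ and $h'$. Then $h$ and $h'$ have the same finite-dimensional distributions on $(0,\infty)$.*

### 1.3. Ideas in the proof of Theorem 1.2

Perturb finitely many of the first and last parameters $\theta_i$. The boundary-to-boundary free energy then approximates $\sup_{x,y}(F_a(x)+S(x,y)+F'_b(y))$, where $S$ is a subsequential limit of the free energy. The formula of [IMS22] shows that this statistic has the same law as in exponential last passage percolation. Theorem 1.3, applied on each side, identifies the KPZ fixed point marginals of $S$. The characterization in [DZ26] then identifies the landscape.

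The strategy of testing against perturbed rows is due to Virág [Vir20], who proved the full-space analogue of Theorem 1.3, with $P_a$ in place of $F_a$. His argument needs all the Brownian motions to start from one point. In a half-space every perturbed row is also a perturbed column, and the resulting corner destroys this property.

Our new step removes the corner (Proposition 3.3). The law of $F_a$ is given by a Pfaffian. To $n$ given rows we add $n$ rows with very large parameters, and take a signed combination for which their block of the Pfaffian vanishes. What remains is a determinant, and it converges to the law of $P_a$.

### 1.4. Related works on half-space polymers

For the half-space log-gamma polymer, limit laws in the regime (1.2) are known for point-to-line free energies [BW23] and at the boundary [IMS22, ZZ26]. Stationary measures were found in [BC23], and the bound phase $\alpha<0$ is studied in [DaZ24]. In the bulk, the limit is the full-space landscape [Zh26]. The process-level limit near the boundary is described as expected but unproved in [DDY26].

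At zero temperature, the half-space KPZ fixed point is due to X. Zhang [Zha24], the half-space Airy line ensembles were built in [DY25, DSY26], and the landscape in [DZ26]. Polynuclear growth is treated in [Ch26]. Dauvergne and Zhang point out that, for positive temperature models, the missing ingredient in their framework is convergence to the half-space KPZ fixed point. We supply it for the log-gamma polymer.

**Organization.** Section 2 studies the perturbed polymer. Section 3 proves Theorem 1.3, and Section 4 proves Theorems 1.1 and 1.2. Appendix A contains the asymptotic analysis.

**Notations and conventions.** Brownian motions have variance $2$. We write $\omega_v=\sigma^{-1}(\log W_v+\Psi(\theta))$. A sequence is *upper-tight* if its positive part is tight. For an antisymmetric kernel $K$ we write
$$\mathrm{Pf}_s(K)=\mathrm{Pf}(J-L)_{L^2(s,\infty)},\qquad L=\begin{pmatrix}K&-\partial_yK\\-\partial_xK&\partial_x\partial_yK\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
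Upper semicontinuous functions with values in $[-\infty,\infty]$ form a compact metrizable space in the hypograph topology. There $S_N\to S$ means that $\limsup S_N(u_N)\le S(u)$ whenever $u_N\to u$, and that $S_N(u_N)\to S(u)$ for some $u_N\to u$.

## 2. Boundary statistics of the polymer

In Sections 2.1 and 2.2 we collect the inputs. In Section 2.3 we pass to the limit in the perturbed model.

### 2.1. The zero temperature model

Multiply all parameters in (1.1) by $\varepsilon$ and let $\varepsilon\downarrow0$. Then $\varepsilon\log W_v$ becomes exponential, with the parameter in (1.1) as its rate, and $\varepsilon\log Z$ becomes a last passage value.

For this *zero temperature model* we keep the notation above, with $\Psi(z)$ replaced by $-1/z$ and $\theta=\frac12$. Thus $\sigma=2^{4/3}N^{1/3}$ and $\ell=2^{5/3}N^{2/3}$. We take $\alpha=\mu/\sigma$ if $\mu<\infty$, and $\alpha=\frac12$ if $\mu=\infty$.

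**Theorem 2.1** ([DZ26, Theorem 1.1, Proposition 1.7 and Section 1.2]). *Write $\mathcal L=\mathcal L^{-\mu}$.*

*(a) The conclusion of Theorem 1.2 holds for the zero temperature model.*

*(b) We have $\mathcal L(x,r;y,t)=\max_z[\mathcal L(x,r;z,s)+\mathcal L(z,s;y,t)]$ for $r<s<t$. By the two-point tail bounds there, $\mathbb E|\mathcal L(u)-\mathcal L(u')|^p\le C_p|u-u'|^{p/4}$ on compact sets, for every $p\ge1$.*

*(c) Let $\mathcal M$ be a random continuous function on $\mathbb H^2_\uparrow$. Suppose it satisfies the reverse triangle inequality and has independent increments over disjoint time intervals. Suppose also that it has KPZ fixed point marginals, that is,*
$$\max_{i,j}\big[f_i+\mathcal M(x_i,s;y_j,t)+g_j\big]\overset{(d)}{=}\max_{i,j}\big[f_i+\mathcal L(x_i,s;y_j,t)+g_j\big]\tag{2.1}$$
*for all $s<t$ and all finite families $x_i,y_j\ge0$ and $f_i,g_j\in\mathbb R$. Then $\mathcal M\overset{(d)}{=}\mathcal L$.*

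### 2.2. Exact formulas

In this subsection the parameters are general, and $Z_m=Z((1,1);(m,m))$. A list of numbers is *admissible* if the sum of any two of its entries is positive.

**Theorem 2.2** ([IMS22, Theorem 5.10]). *Let $\alpha,\theta_1,\dots,\theta_m>0$ and $\frac1{2m}<d<\min(\frac12,\alpha,\theta_1,\dots,\theta_m)$. Then $\mathbb E\exp(-e^{-s}Z_m)=\mathrm{Pf}_s(K)$, where*
$$K(x,y)=\iint_{(d+\mathrm i\mathbb R)^2}\mathcal G(z)\mathcal G(w)\,\Gamma(2z)\Gamma(2w)\frac{\sin\pi(z-w)}{\sin\pi(z+w)}\,e^{-zx-wy}\frac{dz\,dw}{(2\pi\mathrm i)^2},\qquad \mathcal G(z)=\frac{\Gamma(\alpha-z)}{\Gamma(\alpha+z)}\prod_{i=1}^m\frac{\Gamma(\theta_i-z)}{\Gamma(\theta_i+z)}.$$

The symmetry in the next lemma goes back to [BBC20]. The moment identity is a half-space version of the one in [EJS20].

**Lemma 2.3.** *Let $(\alpha,\theta_1,\dots,\theta_m)$ be admissible.*

*(a) The law of $Z_m$ is symmetric in these $m+1$ parameters.*

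*(b) If $\theta_i>\max(\alpha,\theta_1)$ for all $i\ge2$, then*
$$\mathbb E\big[(Z_m/W_{1,1})^{\alpha+\theta_1}\big]=\prod_{i=2}^m\frac{\Gamma(\theta_i-\alpha)\,\Gamma(\theta_i-\theta_1)}{\Gamma(\theta_i+\alpha)\,\Gamma(\theta_i+\theta_1)}.$$

*Proof.* (a) The case $m=1$ is trivial. For $m\ge2$ and parameters above $\frac12$, the symmetry is visible in Theorem 2.2. The Laplace transform of $Z_m$ is real analytic on the convex set of admissible parameters, so the symmetry extends to that set.

(b) Write $Z(i,j)=Z((1,1);(i,j))$, $U_{i,j}=Z(i,j)/Z(i-1,j)$ and $V_{i,j}=Z(i,j)/Z(i,j-1)$. Then
$$Z_m/W_{1,1}=\prod_{i=2}^mW_{i,1}\prod_{j=2}^mV_{m,j}.$$
Tilting by $W_{i,1}^{\alpha+\theta_1}$ makes $U_{i,1}=W_{i,1}$ a $\mathrm{Gamma}^{-1}(\theta_i-\alpha)$ variable and produces the factor $\Gamma(\theta_i-\alpha)/\Gamma(\theta_i+\theta_1)$. We have $V_{j,j}=W_{j,j}$, and for $i>j\ge2$,
$$U_{i,j}=W_{i,j}(1+U_{i,j-1}/V_{i-1,j}),\qquad V_{i,j}=W_{i,j}(1+V_{i-1,j}/U_{i,j-1}).$$
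By [Sep12, Lemma 3.2], this update preserves independence and the laws $U\sim\mathrm{Gamma}^{-1}(\theta_i-\alpha)$ and $V\sim\mathrm{Gamma}^{-1}(\theta_j+\alpha)$. By induction over columns, the $V_{m,j}$ are independent with these laws under the tilted measure. Each contributes $\Gamma(\theta_j-\theta_1)/\Gamma(\theta_j+\alpha)$. ∎

Letting $\varepsilon\downarrow0$, part (a) holds at zero temperature. By Fatou's lemma, so does (b) as an upper bound, with $\Gamma(z)$ replaced by $1/z$.

### 2.3. The perturbed polymer

Let $n/N\to t>0$, $a\in\mathbb R^k$ and $b\in\mathbb R^l$, with $(\mu,a,b)$ admissible. Keep $\theta_i=\theta$ for $1\le i\le n$, and put
$$\theta_{j-k}=(a_j+o(1))/\sigma\quad(1\le j\le k),\qquad\theta_{n+l+1-j}=(b_j+o(1))/\sigma\quad(1\le j\le l).$$
Define $Y_N(a,b)=H_N((1-k,1-k);(n+l,n+l))$.

**Proposition 2.4.** *Suppose $\mu\in(0,\infty]$ and all entries of $a,b$ are positive, allowing $k=l=0$. Then, in both models, $\mathbb P(Y_N(a,b)\le s)$ converges to the same limit $\Phi_t(s;\mu,a,b)$. Moreover, $\Phi_t(s;\mu,a,b)\to\Phi_t(s;\infty,a,b)$ as $\mu\to\infty$.*

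The proof is given in Appendix A. Next, define
$$S_N\Big(\frac{i-1}\ell,\frac{n-j}\ell\Big)=H_N\big((i,1);(n,j)\big),\qquad1\le i,j\le n,$$
and set $S_N=-\infty$ elsewhere on $[0,\infty)^2$.

**Proposition 2.5.** *Let $\mu$ be finite. In either model, suppose $S_N\to S$ in law in the hypograph topology along a subsequence. Then $\sup(S(x,y)-(2|\mu|+2)(x+y))<\infty$ almost surely. For admissible $(\mu,a,b)$ with $k,l\ge1$, along the same subsequence,*
$$Y_N(a,b)\Longrightarrow\sup_{x,y\ge0}\big[F_a(x)+S(x,y)+F'_b(y)\big],$$
*where $F'_b$ is a copy of $F_b$ and the three terms are independent.*

*Proof.* **Step 1.** We show that $Y_N(a,b)$ is upper-tight. By Lemma 2.3(a), we may place the two smallest entries $u\le v$ of $(\mu,a,b)$ on the boundary and in the first row. Decreasing parameters stochastically increases the weights, so we may assume that every other entry $c$ exceeds $v$. Lemma 2.3(b) and Taylor expansion give
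$$\limsup_N\mathbb E\,e^{(u+v)(Y_N-\omega_{1-k,1-k})}\le e^{t(u^3+v^3)/3}\prod_c\frac{(c+u)(c+v)}{(c-u)(c-v)}.$$
Since $u+v>0$ and $\omega_{1-k,1-k}$ is tight, the claim follows.

**Step 2.** We describe the perturbed rows and columns. Put
$$F_N\big(\tfrac{i-1}\ell\big)=H_N((1-k,1-k);(i,0)),\qquad F_N'\big(\tfrac{n-j}\ell\big)=H_N((n+1,j);(n+l,n+l)).$$
At sites where two perturbed parameters meet, counting $\alpha$ as one, $\omega_v$ converges to an exponential variable with the corresponding rate. Along the row with parameter $a_j$, the $\omega_v$ with column in $[1,n]$ are i.i.d., with mean $(-2a_j+o(1))/\ell$ and variance $(2+o(1))/\ell$. Their partial sums $R_j(x)$ converge to Brownian motion with drift $-2a_j$. By Kolmogorov's inequality on dyadic blocks, $\sup_x(|R_j(x)+2a_jx|-\varepsilon x)$ is tight for each $\varepsilon>0$.

Only polynomially many paths contribute to $F_N$. So we may replace the sum over paths by a maximum, at a cost $O(\sigma^{-1}\log N)$. Hence $F_N\Rightarrow F_a$ locally uniformly. Moreover, with $C_N$ denoting a tight sequence,
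$$F_N(x)\le C_N-(2\min a-\varepsilon)x,\qquad\text{and, if }k=1,\quad F_N(x)\ge-C_N-(2a_1+\varepsilon)x.\tag{2.2}$$
The upper bound also holds for paths ending in a lower perturbed row. By reflection, the same statements hold for $F_N'$ and $b$.

**Step 3.** We decompose the paths. Those which avoid the homogeneous triangle traverse the whole length of the perturbed rows and columns. By (2.2), their total contribution on the scale of $H_N$ is at most $C_N-2(\min a+\min b-\varepsilon)(n-1)/\ell$, which tends to $-\infty$. The remaining paths contribute
$$\max_{x,y}\big[F_N(x)+S_N(x,y)+F'_N(y)\big]+O(\sigma^{-1}\log N),\tag{2.3}$$
and this maximum is at most $Y_N$.

Apply the last observation with $k=l=1$, and use Step 1 and the lower bound in (2.2). Since admissibility is an open condition, $\sup(S_N-2a'x-2b'y)$ is upper-tight whenever $(\mu,a',b')$ is admissible.

The choice $a'=b'=|\mu|+1$ gives the linear bound on $S$. The choice $a'=\min a-\varepsilon$, $b'=\min b-\varepsilon$ gives $F_N+S_N+F'_N\le C_N-\varepsilon(x+y)$. This bound, hypograph convergence of $S_N$, and locally uniform convergence of $F_N$ and $F_N'$ together imply convergence of (2.3). ∎

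## 3. Removing the corner and proof of Theorem 1.3

Section 3.1 gives a Pfaffian formula for the law of $F_a$. Section 3.2 recovers the law of $P_a$ from it, and Section 3.3 concludes. A *barrier* is a lower semicontinuous function $\varphi:[0,\infty)\to(-\infty,\infty]$.

### 3.1. A Pfaffian formula

For $\lambda_1>\dots>\lambda_k$, let $\mathrm{GT}(\lambda)$ be the set of real Gelfand–Tsetlin patterns $(\lambda^1,\dots,\lambda^k=\lambda)$. The *edge* of a pattern is $(\lambda^1_1,\dots,\lambda^k_1)$. Writing $|\lambda^j|$ for the sum of row $j$, we have
$$\int_{\mathrm{GT}(\lambda)}e^{-\sum_ja_j(|\lambda^j|-|\lambda^{j-1}|)}=\frac{\det[e^{-a_i\lambda_j}]}{\prod_{i<j}(a_j-a_i)}.\tag{3.1}$$
Let $X_a^{[\lambda]}$ denote $X_a^v$, where $v$ is the edge of an independent pattern whose density is proportional to this integrand.

**Theorem 3.1** ([War07] for $a=0$; [FF14] and [AOW19, Section 3] with drifts). *The process $X_a^{[\lambda]}$ is distributed as the top curve of $k$ non-colliding Brownian motions with drifts $-2a_i$, started from $\lambda$. This is the Doob transform by (3.1) of Brownian motions killed on collision.*

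Fix a barrier $\varphi$ and a driftless Brownian motion $B$. For $a>\max(0,-\mu)$ and $\lambda\ge0$, put
$$e_a(\lambda)=(a+\mu)e^{-a\lambda},\qquad u_a(\lambda)=e_a(\lambda)\,\mathbb P\big(\lambda+B(x)-2ax\le\varphi(x)\text{ for all }x\ge0\big).$$
For distinct $a_i$ we have
$$\mathbb P(X_a^{[\lambda]}\le\varphi)=\det[u_{a_i}(\lambda_j)]\big/\det[e_{a_i}(\lambda_j)].\tag{3.2}$$
When $\varphi$ is finite at only finitely many points, this follows from Theorem 3.1, the Karlin–McGregor formula, Andréief's identity and Girsanov's theorem. In general, exhaust a countable dense subset of the graph of $\varphi$.

Define the antisymmetric form
$$\langle u,w\rangle=\int_0^\infty\!\!\int_0^\infty\mathrm{sgn}(\lambda-\lambda')\,e^{-\mu|\lambda-\lambda'|}\,u(\lambda)w(\lambda')\,d\lambda\,d\lambda'.$$
Direct integration gives, for $b\ne\mu$ in the second formula,
$$\langle e_a,e_b\rangle=Q(a,b):=\frac{b-a}{a+b},\qquad\langle u,e_b\rangle=\int_0^\infty u(\lambda)\,\frac{(b+\mu)e^{-\mu\lambda}-2be^{-b\lambda}}{b-\mu}\,d\lambda.\tag{3.3}$$

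**Lemma 3.2.** *For even $k$ and $a_i>\max(0,-\mu)$,*
$$\mathrm{Pf}[Q(a_i,a_j)]\;\mathbb P(F_a\le\varphi)=\mathrm{Pf}[\langle u_{a_i},u_{a_j}\rangle].$$

*Proof.* Both sides vanish if two of the $a_i$ agree, so assume they are distinct. Extend the corner to a symmetric matrix. Its density is proportional to $\exp(-\sum_ia_i\,\mathrm{row}_i-\mu\,\mathrm{tr})$, where $\mathrm{row}_i$ is the $i$th row sum.

The symmetric RSK correspondence [BR01] maps this matrix, with constant Jacobian, to a nonnegative pattern. The edge of the pattern is the vector $v$ defining $F_a$. Moreover, $|\lambda^j|-|\lambda^{j-1}|=\mathrm{row}_j$ and $\lambda_1-\lambda_2+\lambda_3-\cdots=\mathrm{tr}$. Hence $F_a=X_a^{[\lambda]}$, where $\lambda_1>\dots>\lambda_k>0$ has density proportional to
$$e^{-\mu(\lambda_1-\lambda_2+\cdots)}\det[e_{a_i}(\lambda_j)].$$
The first factor equals $\mathrm{Pf}[\mathrm{sgn}(\lambda_i-\lambda_j)e^{-\mu|\lambda_i-\lambda_j|}]$. The lemma follows from (3.2) and de Bruijn's formula. ∎

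### 3.2. From $F_a$ to $P_a$

**Proposition 3.3.** *Fix distinct $a_1,\dots,a_n>|\mu|$. There are a finite set $\mathsf M\subset[1,\infty)$ and real coefficients $\beta_A(m)$, $m\in\mathsf M^n$, with the following property. Let $h$ be a deterministic upper semicontinuous function bounded above by an affine function, and let $\chi\in C_c(\mathbb R)$. Then*
$$\sum_{m\in\mathsf M^n}\beta_A(m)\int\chi(c)\,\mathbb P\big(F_{(Am,a)}+h\le c\big)\,dc\ \xrightarrow[A\to\infty]{}\ \int\chi(c)\,\mathbb P(P_a+h\le c)\,dc.$$
*The left side is bounded uniformly in $h$ and in large $A$.*

The coefficients come from the following lemma.

**Lemma 3.4.** *There are a finite set $\mathsf M\subset[1,\infty)$ and functions $\nu_1,\dots,\nu_n:\mathsf M\to\mathbb R$, depending continuously on a parameter $\gamma$ near $0$, such that for $1\le i,j\le n$ and $0\le r<n$,*
$$\sum_m\nu_j(m)\frac{m+\gamma}{m-\gamma}=0,\qquad\sum_m\nu_j(m)\frac{m^{-r}}{m-\gamma}=\mathbf 1_{r=j-1},\qquad\sum_{m,m'}\nu_i(m')\nu_j(m)Q(m',m)=0.\tag{3.4}$$

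*Proof.* The third condition is automatic for $i=j$. Given $\nu_1,\dots,\nu_{j-1}$, we must solve $n+j$ linear equations for $\nu_j$. At $\gamma=0$, their coefficient functions are
$$1,\ m^{-1},\ \dots,\ m^{-n},\qquad g_i(m)=\sum_{m'}\nu_i(m')\frac{m-m'}{m+m'}\quad(i<j).$$
These rational functions are linearly independent. Indeed, if $\sum c_ig_i$ has no pole on the negative axis, then $\sum c_i\nu_i=0$. The second condition in (3.4) then forces every $c_i=0$.

So there are $n+j$ points of $[1,\infty)$ at which the matrix of the system is invertible. It stays invertible for small $\gamma$. Take $\nu_j$ to be the solution supported on these points. ∎

*Proof of Proposition 3.3.* Put $\gamma=\mu/A$, $d=n(n+1)/2$ and $\varphi=c-h$. Set
$$w_j=\sum_m\nu_j(m)u_{Am},\qquad w_j^0=\sum_m\nu_j(m)e_{Am}.$$
Let $T_A(c)$ be the Pfaffian of the form $\langle\cdot,\cdot\rangle$ on the $2n$ functions $w_1,\dots,w_n,u_{a_1},\dots,u_{a_n}$. By multilinearity and Lemma 3.2,
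$$T_A(c)=\sum_{m\in\mathsf M^n}\tilde\beta_A(m)\,\mathbb P(F_{(Am,a)}\le\varphi),\tag{3.5}$$
where the $\tilde\beta_A(m)$ are bounded and do not depend on $\varphi$. We will take $\beta_A$ to be a constant multiple of $A^d\tilde\beta_A$. Put
$$\eta=(\log A)^2/A,\qquad\zeta=\inf_x(\varphi(x)+Ax)=c-\sup_x(h(x)-Ax).$$
Constants below do not depend on $h$ or $c$.

**Step 1.** We show that the values of $c$ with $\zeta<\eta$ are negligible. Let $F=F_{(Am,a)}$, and let $B_{2n}$ be its last Brownian motion, which has drift $-2a_n$. Since $F\ge F(0)+B_{2n}$, the event $F\le\varphi$ implies
$$F(0)\le\zeta+E,\qquad E:=\sup_x(-B_{2n}(x)-Ax).$$
Here $E$ is exponential with rate $A-2a_n$ and is independent of $F(0)$.

The value $F(0)$ dominates each of the $d$ corner variables whose rates involve only $a$ and $\mu$. So $\mathbb P(F(0)\le y)\le C\max(y,0)^d$. By (3.5),
$$|T_A(c)|\le C\eta^d\quad\text{if }|\zeta|<\eta,\qquad|T_A(c)|\le Ce^{-A\eta/2}\quad\text{if }\zeta\le-\eta.$$
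The set of $c$ with $|\zeta|<\eta$ has length at most $2\eta$. Therefore
$$A^d\int_{\{\zeta<\eta\}}|\chi\,T_A|\,dc\le C\big(A^d\eta^{d+1}+A^de^{-A\eta/2}\big)\longrightarrow0 .$$

**Step 2.** For $\zeta\ge\eta$, we reduce $T_A$ to a determinant. Let $\|u\|=\int_0^\infty e^{|\mu|\lambda}|u(\lambda)|\,d\lambda$, so that $|\langle u,w\rangle|\le\|u\|\|w\|$. All the functions in the Pfaffian have bounded norm.

Let $b\in A\mathsf M$. If $\lambda+B(x)-2bx$ crosses $\varphi$, then $\lambda+B(x)-Ax$ exceeds $\zeta$. This has probability at most $\min(1,e^{-A(\zeta-\lambda)})\le e^{-A(\zeta-\lambda)/2}$. Hence $\|u_b-e_b\|\le Ce^{-A\eta/2}$, and we may replace each $w_j$ by $w_j^0$ with an error of this order.

Since $Q$ is scale invariant, the third condition in (3.4) gives $\langle w_i^0,w_j^0\rangle=0$. A Pfaffian with a vanishing $n\times n$ diagonal block is a determinant, up to a sign depending only on $n$. Thus
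$$T_A(c)=\pm\det[\langle u_{a_i},w_j^0\rangle]+O(e^{-A\eta/2}).$$

**Step 3.** We compute the limit of this determinant. The first condition in (3.4) cancels the term $e^{-\mu\lambda}$ in (3.3). Thus
$$\langle u,w_j^0\rangle=\int_0^\infty u(\lambda)\xi_j(A\lambda)\,d\lambda,\qquad\xi_j(y)=-2\sum_m\nu_j(m)\frac{m}{m-\gamma}e^{-my}.$$
We have $|\xi_j(y)|\le Ce^{-y}$. By the second condition in (3.4), $\int_0^\infty y^r\xi_j(y)\,dy=-2\,r!\,\mathbf 1_{r=j-1}$ for $0\le r<n$. Andréief's identity and (3.2) give
$$A^d\det[\langle u_{a_i},w^0_j\rangle]=\int_{y_1>\dots>y_n>0}A^{n(n-1)/2}\det[e_{a_i}(y_j/A)]\;\det[\xi_i(y_j)]\;\mathbb P\big(X_a^{[y/A]}\le\varphi\big)\,dy.\tag{3.6}$$

Let $\Delta(y)=\prod_{i<j}(y_i-y_j)$. By (3.1), $A^{n(n-1)/2}\det[e_{a_i}(y_j/A)]$ is bounded by $C\Delta(y)$ and converges to a nonzero multiple of $\Delta(y)$. In particular, (3.6) is uniformly bounded. The moments of the $\xi_j$ show that $\int\Delta(y)\det[\xi_i(y_j)]\,dy$ is a nonzero constant.

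The edge of a pattern in $\mathrm{GT}(y/A)$ lies in $[0,y_1/A]^n$. So $P_a\le X_a^{[y/A]}\le P_a+y_1/A$. For almost every $c$, therefore, (3.6) converges to $C_a\,\mathbb P(P_a+h\le c)$, where $C_a\neq0$ does not depend on $h$.

Finally, $\zeta\uparrow c-h(0)$ as $A\to\infty$. If $c>h(0)$, then eventually $\zeta\ge\eta$. If $c<h(0)$, then $\zeta<\eta$ and also $\mathbb P(P_a+h\le c)=0$. Dominated convergence in $c$, together with Steps 1 and 2, proves the proposition with $\beta_A=\pm C_a^{-1}A^d\tilde\beta_A$. ∎

### 3.3. Proof of Theorem 1.3

Increase $A_0$ so that $A_0>|\mu|+|D|$. Take expectations over $h$ and $h'$ in Proposition 3.3, using the uniform bound. We obtain
$$\sup(P_a+h)\overset{(d)}{=}\sup(P_a+h')\qquad\text{for all distinct }a_1,\dots,a_n>A_0.\tag{3.7}$$
The rest of the proof adapts the time inversion argument of [Vir20], which builds on [DW08].

**Step 1.** We pass from drifts to initial heights. For a process $X$, let $\hat X(x)=xX(1/x)$ and $\hat X(0)=0$.

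Let $\mathbf B$ be a Hermitian Brownian motion. The process $P_a$ is distributed as the top eigenvalue of $\mathbf B(x)-2x\,\mathrm{diag}(a)$, and $X_0^{[\lambda]}$ as the top eigenvalue of $\mathbf B(x)+\mathrm{diag}(\lambda)$; see [FF14, Vir20]. By time inversion of $\mathbf B$, the process $P_a$ has the law of $\hat X_0^{[\lambda]}$, where $\lambda$ is $-2a$ in decreasing order.

Fix a continuous function $\chi$ on $[-\infty,\infty]$. For $v_1\le\dots\le v_n<-2A_0$, put
$$V(v)=\mathbb E\chi\big(\sup(\hat X_0^v+h)\big)-\mathbb E\chi\big(\sup(\hat X_0^v+h')\big).$$
This is continuous in $v$, because $|\hat X_0^v(x)-\hat X_0^{v'}(x)|\le x|v-v'|_\infty$ and $\hat X_0^v(x)/x\to v_n<-|D|$ as $x\to\infty$. By (3.7),
$$I_nV(\lambda):=\int_{\mathrm{GT}(\lambda)}V(\text{edge})=0\qquad\text{whenever }-2A_0>\lambda_1>\dots>\lambda_n.$$
Now $I_nV(\lambda)$ is the integral of $I_{n-1}[V(\cdot,\lambda_1)]$ over $\prod_{i<n}[\lambda_{i+1},\lambda_i]$. Differentiating successively in $\lambda_n,\lambda_{n-1},\dots,\lambda_2$ gives $I_{n-1}[V(\cdot,\lambda_1)](\lambda_2,\dots,\lambda_n)=0$. By induction $V=0$. Hence
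$$\sup(\hat X_0^v+h)\overset{(d)}{=}\sup(\hat X_0^v+h')\qquad\text{for all such }v.\tag{3.8}$$

**Step 2.** We choose $v$ so that $\hat X_0^v$ approximates finitely many narrow wedges. Fix $0<x_1<\dots<x_r$ and $f_1,\dots,f_r\in\mathbb R$. For large $c$, set
$$j_i=\lfloor c^2/(2x_i)\rfloor,\qquad b_i=2j_i/(c+f_i),\qquad n=j_1,\qquad j_{r+1}=0.$$
Put $v_j=-b_i$ for $n-j_i<j\le n-j_{i+1}$. Since $b_i\sim c/x_i$, this vector is allowed in (3.8).

We have $\hat X_0^v(x)=\max_i(L_i(x)-b_ix)$. Here $L_i$ is the time inversion of last passage across the top $j_i$ lines. It is distributed as the top curve of $j_i$ non-colliding Brownian motions started from $0$.

The bound of [DV21, Proposition 4.3] states that, with probability at least $1-C e^{-M^{3/2}/C}$, the top curve of $j$ such motions is at most
$$2\sqrt{2jx}+\sqrt{2x}\,j^{-1/6}\big[M+C\log^{2/3}(j^{1/3}|\log x|+1)\big]\qquad\text{for all }x>0.$$
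Together with the Tracy–Widom limit at $x_i$, this gives, in probability as $c\to\infty$,
$$L_i(x)\le2\sqrt{2j_ix}+o(1)(1+x)\ \text{ for all }x,\qquad L_i(x_i)=2\sqrt{2j_ix_i}+o(1).$$
Moreover,
$$2\sqrt{2j_ix}-b_ix=c+f_i-b_i\big(\sqrt x-\sqrt{x_i^*}\big)^2,\qquad x_i^*=\frac{(c+f_i)^2}{2j_i}=x_i+O(1/c).$$
Here $b_i\to\infty$ and $b_i/c^2\to0$. Upper semicontinuity and the linear bound on $h$ therefore give
$$\sup(\hat X_0^v+h)-c\longrightarrow\max_i(f_i+h(x_i))$$
in probability in $[-\infty,\infty)$. The same holds for $h'$. By (3.8), the two maxima have the same law for every choice of the $f_i$. These laws determine the joint distribution functions at $x_1,\dots,x_r$. ∎

**Corollary 3.5.** *Let $S,S'$ be random upper semicontinuous functions on $[0,\infty)^2$. Suppose that $\sup(S-D(x+y))<\infty$ almost surely, and likewise for $S'$. Suppose also that $\sup(F_a+S+F'_b)$ and $\sup(F_a+S'+F'_b)$ have the same law whenever all entries of $a,b$ exceed some $A_0$. Then*
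$$\max_{i,j}[f_i+S(x_i,y_j)+g_j]\overset{(d)}{=}\max_{i,j}[f_i+S'(x_i,y_j)+g_j]$$
*for all finite families $x_i,y_j>0$ and $f_i,g_j\in\mathbb R$.*

*Proof.* For $b$ with large entries, $h(x)=\sup_y(S(x,y)+F'_b(y))$ is upper semicontinuous and linearly bounded. Apply Theorem 1.3 to it. The conclusion is the hypothesis of Theorem 1.3 for the function $y\mapsto\max_i(f_i+S(x_i,y))$. Apply the theorem again. ∎

## 4. Convergence to the landscape: proof of Theorems 1.1 and 1.2

We first bound short polymers from below. Section 4.2 then derives landscape convergence from the boundary statistics, and Section 4.3 treats the three ranges of $\mu$.

Write $[x,t]=(\lfloor Nt\rfloor+\lfloor\ell x/2\rfloor,\lfloor Nt\rfloor-\lfloor\ell x/2\rfloor)$. The variables $\log W_v$ have uniformly exponential tails. So $\max|\omega_v|\to0$ in probability over $\hat v$ in a compact set, and
$$H_N(p;r)\ge H_N(p;q)+H_N(q;r)-o(1)\tag{4.1}$$
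uniformly on such sets.

### 4.1. A preparatory lemma

We use the following full-space estimate, which is also applied to the half-space model in [Zh26].

**Theorem 4.1** ([BSS24, Theorem 3.18]). *Consider i.i.d. $\mathrm{Gamma}^{-1}(2\theta)$ weights. Let $R$ be the parallelogram $\{0\le i+j\le2M,\ |i-j|\le2M^{2/3}\}$, and let $Z^R$ count only paths inside $R$. For large $M$ and $\tau$,*
$$\mathbb P\Big(\min_{p\in R,\ p_1+p_2\le9M/5}\big[\log Z^R(p;(M,M))+(2M-p_1-p_2)\Psi(\theta)\big]\le-\tau M^{1/3}\Big)\le Ce^{-\tau/C}.$$

Call a pair $p,q$ *$\delta$-short* if the time coordinate of $\hat q-\hat p$ lies in $[\delta/2,\delta]$ and its space coordinate lies in $[-\delta,\delta]$.

**Lemma 4.2.** *For every $\varepsilon>0$ and every compact $K\subset[0,\infty)\times\mathbb R$,*
$$\lim_{\delta\downarrow0}\limsup_{N\to\infty}\mathbb P\big(H_N(p;q)<-\varepsilon\text{ for some $\delta$-short pair with }\hat p,\hat q\in K\big)=0.$$

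*Proof.* An endpoint on the diagonal can be moved off it by one step, at cost $o(1)$. Put $M=\lfloor\delta N\rfloor$. Take a grid of points $z$, with spacing about $M/20$ along the diagonal and about $M^{2/3}$ in $z_1-z_2$, starting from $z_1-z_2=\lfloor 2M^{2/3}\rfloor+1$.

To each $z$ attach the translate of $R$ that ends at $z$, and its reflection through $z$. Both lie strictly below the diagonal, where the weights are i.i.d.

For small $\delta$, we have $\delta\ell+2\le M^{2/3}/2$. Hence every $\delta$-short pair has a grid point $z$, near its midpoint in time, such that Theorem 4.1 applies to $(p;z)$ and its reflected version applies to $(z;q)$. There are $O(\delta^{-5/3})$ relevant grid points. Apply Theorem 4.1 with $\tau=\varepsilon\sigma/(3M^{1/3})\asymp\varepsilon\delta^{-1/3}$, and conclude by a union bound and (4.1). ∎

### 4.2. From boundary statistics to the landscape

**Proposition 4.3.** *Let $\mu$ be finite. Suppose that, for every $t>0$ and all nonempty $a,b$ with entries above $|\mu|$, the statistic $Y_N(a,b)$ has the same limit in law in the two models. Then the conclusion of Theorem 1.2 holds.*

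*Proof.* Write $\mathcal L=\mathcal L^{-\mu}$. At zero temperature, $S_N$ converges to $\mathcal L(\cdot,0;\cdot,t)$ by Theorem 2.1(a). By Proposition 2.5 and Corollary 3.5, every subsequential hypograph limit $S$ for the polymer satisfies
$$\max_{i,j}[f_i+S(x_i,y_j)+g_j]\overset{(d)}{=}\max_{i,j}[f_i+\mathcal L(x_i,0;y_j,t)+g_j]\qquad(x_i,y_j>0).\tag{4.2}$$

**Step 1.** We prove convergence of the KPZ fixed point marginals. Fix $s<t$ and finite families $x_i,y_j\ge0$ and $f_i,g_j\in\mathbb R$. Put
$$D_N=\max_{i,j}\big[f_i+H_N([x_i,s];[y_j,t])+g_j\big].$$
Let $S_N^\pm$ be the translates of $S_N$ built on the triangles between times $s\mp3\delta/4$ and $t\pm3\delta/4$. Pass to a joint subsequential limit $(D_\infty,S^+,S^-)$, and put $x_i'=x_i+\delta/2$ and $y_j'=y_j+\delta/2$.

Work outside the event in Lemma 4.2. By (4.1), each $H_N([x_i,s];[y_j,t])$ is at most $2\varepsilon+o(1)$ plus the value of $S_N^+$ at a lattice point tending to $(x_i',y_j')$. It is also at least $-2\varepsilon-o(1)$ plus the value of $S_N^-$ at *any* lattice point near $(x_i',y_j')$. The two parts of the definition of hypograph convergence now give
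$$\max_{i,j}[f_i+S^-(x'_i,y'_j)+g_j]-2\varepsilon\le D_\infty\le\max_{i,j}[f_i+S^+(x'_i,y'_j)+g_j]+2\varepsilon,$$
with probability tending to $1$ as $\delta\downarrow0$.

The laws of the two outer maxima are given by (4.2). Let $\delta\downarrow0$ and then $\varepsilon\downarrow0$, and use continuity of $\mathcal L$. We find that $D_N$ converges in law to the right side of (2.1).

**Step 2.** We identify the finite-dimensional distributions. By Step 1, the values $H_N([x,s];[y,t])$ at rational points are tight. Let $\mathcal M$ be a joint subsequential limit.

It satisfies (2.1) by Step 1, and the reverse triangle inequality by (4.1). It has independent increments, because paths over disjoint time intervals can share only their endpoints, whose weights are negligible.

To apply Theorem 2.1(c), we check that $\mathcal M$ extends continuously. We claim that if $u,u'$ differ in one coordinate, then $(\mathcal M(u),\mathcal M(u'))$ has the law of $(\mathcal L(u),\mathcal L(u'))$. For a space coordinate this follows from (2.1). For $t<t'$, we have
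$$\sup_{z\in\mathbb Q_{\ge0}}\big[\mathcal M(x,s;z,t)+\mathcal M(z,t;y,t')\big]\le\mathcal M(x,s;y,t').$$
The two sides have the same law, by independence, (2.1) and Theorem 2.1(b). So they agree almost surely, which proves the claim for the final time. The initial time is handled in the same way.

The moment bounds of Theorem 2.1(b) therefore hold for $\mathcal M$, and the Kolmogorov–Chentsov theorem gives a continuous extension. It inherits the three properties above. Hence $\mathcal M\overset{(d)}{=}\mathcal L$.

**Step 3.** We upgrade to uniform convergence. Fix a compact $K\subset\mathbb H^2_\uparrow$ and a finite rational grid of mesh at most $\delta/8$ covering a neighborhood of the relevant endpoints. For $(\hat p;\hat q)\in K$, choose grid points $p^\pm,q^\pm$ so that $(p^+,p)$, $(p,p^-)$, $(q^-,q)$ and $(q,q^+)$ are all $\delta$-short. Outside the event in Lemma 4.2, (4.1) gives
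$$H_N(p^-;q^-)-2\varepsilon-o(1)\le H_N(p;q)\le H_N(p^+;q^+)+2\varepsilon+o(1),$$
simultaneously for all such $p,q$. The grid values converge jointly to those of the continuous function $\mathcal L$. Letting $\delta\downarrow0$ and then $\varepsilon\downarrow0$ gives convergence in law in the uniform topology on $K$. Skorokhod's representation theorem provides the coupling. ∎

### 4.3. Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.2.* **Case 1: $0<\mu<\infty$.** Combine Propositions 2.4 and 4.3.

**Case 2: $\mu\le0$.** Let all entries of $a,b$ exceed $|\mu|$. By Lemma 2.3(a), we may exchange $\alpha_N$ with the parameter of the first row without changing the law of $Y_N(a,b)$. The boundary parameter is then $(a_1+o(1))/\sigma$, with $a_1>0$.

For this boundary parameter, $S_N$ converges to $\mathcal L^{-a_1}(\cdot,0;\cdot,t)$ in both models, by Case 1 and Theorem 2.1(a). Apply Proposition 2.5 with boundary parameter $a_1$ and rows $(\mu,a_2,\dots,a_k)$. It shows that $Y_N(a,b)$ has the same limit in the two models. So Proposition 4.3 applies.

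**Case 3: $\mu=\infty$.** Fix a finite $\mu'>0$. For large $N$, couple our weights $W$ with weights $W'$ of boundary parameter $\mu'/\sigma$, so that $W'=W$ off the diagonal and $W'\ge W$ on it. Let $p=[x,s]$, $q=[y,t]$, $p_0=[0,s]$ and $q_0=[0,t]$. We claim that
$$0\le H_N'(p;q)-H_N(p;q)\le H'_N(p_0;q_0)-H_N(p_0;q_0).\tag{4.3}$$

Take a path $\pi$ from $p$ to $q$, weighted by $W'$, and a path $\pi_0$ from $p$ to $q_0$, weighted by $W$. Exchange their parts after their last common vertex. This map is injective. After that vertex, $\pi$ lies strictly to the right of $\pi_0$ and so avoids the diagonal. Hence the exchange does not decrease the product of the weights, and
$$Z'(p;q)\,Z(p;q_0)\le Z'(p;q_0)\,Z(p;q).$$
The same argument with time reversed moves $p$ to $p_0$. This proves (4.3), which also holds at zero temperature.

The two terms on the right of (4.3) are ordered. By Proposition 2.4 they converge in law, and their limit laws merge as $\mu'\to\infty$. So their difference tends to $0$ in probability as $N\to\infty$ and then $\mu'\to\infty$.

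At zero temperature, this shows that $\mathcal L^{-\mu'}\to\mathcal L^{-\infty}$ in finite-dimensional distributions. For the polymer, together with Case 1, it then shows that $H_N\to\mathcal L^{-\infty}$ in finite-dimensional distributions. Step 3 of the proof of Proposition 4.3 applies without change and completes the proof. ∎

*Proof of Theorem 1.1.* Take $p=(1,1)$ and $q=(N+sN^{2/3},N-sN^{2/3})$. Then $\hat p\to(0,0)$ and $\hat q=(\Psi'(\theta)\kappa^{-2}s,1)$. Moreover, $\mathcal F_N(s)=\kappa H_N(p;q)+N^{-1/3}\Psi(\theta)$. Apply Theorem 1.2. ∎

## Appendix A. Asymptotics of the Fredholm Pfaffians

We prove Proposition 2.4. Let $c$ run over the entries of $(\mu,a,b)$, and fix $0<\delta<\min c$. We show that the limit is $\Phi_t(s)=\mathrm{Pf}_s(K_\infty)$, where
$$K_\infty(x,y)=\iint_{(\delta+\mathrm i\mathbb R)^2}g(z)g(w)\frac{z-w}{4zw(z+w)}\,e^{-zx-wy}\frac{dz\,dw}{(2\pi\mathrm i)^2},\qquad g(z)=e^{tz^3/3}\prod_c\frac{c+z}{c-z}.\tag{A.1}$$
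The factor with $c=\infty$ is $1$.

We use the following consequence of Hadamard's inequality. If the entries of the matrix kernels converge pointwise and are bounded by $Ce^{-\delta(x+y)}$ on $(s,\infty)^2$, then the Fredholm Pfaffians converge. Since $|c+z|/|c-z|\le(c+\delta)/(c-\delta)$ on the contour, this already gives convergence of $\Phi_t$ as $\mu\to\infty$. The function $\Phi_t$ is also continuous in $s$.

**Step 1: the polymer.** For large $N$, the choice $d=\delta/\sigma$ is allowed in Theorem 2.2. Rescale the integration variables by $\sigma^{-1}$, and replace $x$ by $-2n\Psi(\theta)+\sigma x$, and likewise $y$. Then (A.1) holds with $g$ and the rational factor replaced by
$$g_N(z)=e^{2n\Psi(\theta)z/\sigma}\mathcal G(z/\sigma),\qquad\Lambda_N(z,w)=\sigma^{-2}\,\Gamma\Big(\frac{2z}\sigma\Big)\Gamma\Big(\frac{2w}\sigma\Big)\frac{\sin(\pi(z-w)/\sigma)}{\sin(\pi(z+w)/\sigma)}.$$
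By Taylor expansion, $g_N\to g$ and $\Lambda_N\to(z-w)/(4zw(z+w))$ pointwise.

For $A>d$, we have
$$\Big|\frac{\Gamma(A-d-\mathrm iy)}{\Gamma(A+d+\mathrm iy)}\Big|=\exp\Big(-\int_{-d}^d\mathrm{Re}\,\Psi(A+u+\mathrm iy)\,du\Big).$$
The series for $\Psi$ gives $\mathrm{Re}\,\Psi(A+\mathrm iy)-\Psi(A)\ge\frac12\log(1+y^2/A^2)$. Since $nd\asymp\sigma^2$, for each $p$ and all large $N$,
$$|g_N(\delta+\mathrm iv)|\le g_N(\delta)\Big(1+\frac{v^2}{4\theta^2\sigma^2}\Big)^{-nd}\le C_p(1+v^2)^{-p}.$$

On the line $\mathrm{Re}\,z=d$, Stirling's formula gives $|\Gamma(2z)|\le C(1+|z|)e^{-\pi|\mathrm{Im}\,z|}/|z|$. For $z,w$ on this line we also have $|\sin\pi(z+w)|\ge4d$ and $|\sin\pi(z-w)|\le\pi|z-w|e^{\pi|z-w|}$. Hence, in the rescaled variables,
$$|\Lambda_N(z,w)|\le C(1+|z|)^2(1+|w|)^2 .$$
Dominated convergence now gives $\mathbb E\exp(-e^{\sigma(Y_N-s)+O(1)})\to\Phi_t(s)$, where the $O(1)$ term is deterministic. Since $\sigma\to\infty$ and $\Phi_t$ is continuous, $\mathbb P(Y_N\le s)\to\Phi_t(s)$. In particular $\Phi_t\ge0$.

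**Step 2: a formula at zero temperature.** Let $G$ be the boundary-to-boundary passage time whose parameters, boundary included, are $c_1,\dots,c_m>0$. Suppose first that they are distinct and that $m$ is even.

Apply Lemma 3.2 with rows $c_1,\dots,c_m$, with $\varphi(0)=s>0$ and $\varphi=\infty$ elsewhere. Let the boundary parameter in that lemma tend to infinity. By symmetry in the parameters, $F_c(0)$ converges in law to $G$. Direct integration shows that $\langle u_{c_i},u_{c_j}\rangle\to Q_{ij}-Q^s_{ij}$, where
$$Q_{ij}=Q(c_i,c_j),\qquad Q^s_{ij}=Q_{ij}e^{-(c_i+c_j)s}.$$
Hence
$$\mathbb P(G\le s)^2=\det(I-Q^{-1}Q^s).$$
Schur's identity $\mathrm{Pf}\,Q=\prod_{i<j}Q_{ij}$ and the cofactor formula give
$$(Q^{-1})_{ij}=r_ir_jQ_{ij},\qquad r_i=\prod_{k\ne i}\frac{c_k+c_i}{c_k-c_i}.$$

Let $\mathcal C$ be the contour that runs from $+\infty-2A\mathrm i$ to $\delta-2A\mathrm i$, up to $\delta+2A\mathrm i$, and out to $+\infty+2A\mathrm i$. Here $A>0$ and $\delta<\min c_i$. Define $K$ by (A.1) with the contour $\mathcal C$ and with $g(z)=\prod_i\frac{c_i+z}{c_i-z}$. For $x,y>0$, taking residues gives
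$$K(x,y)=-\sum_{i,j}(Q^{-1})_{ij}\,e^{-c_ix-c_jy}.$$
This kernel has finite rank, and so
$$\mathrm{Pf}_s(K)^2=\det(I+JL)=\det(I-Q^{-1}Q^s)=\mathbb P(G\le s)^2.\tag{A.2}$$
By continuity, (A.2) extends to coinciding parameters. It extends to odd $m$ by adding one parameter and sending it to infinity. Here we use that $|c+z|/|c-z|\le1+|z|/A$ on the two rays, uniformly in $c>0$.

**Step 3: asymptotics at zero temperature.** After dividing the weights by $\sigma$, the parameters are $n$ copies of $A=\sigma/2$, together with $\sigma\alpha_N$ and the entries of $a,b$. We have $A^3=2N$ and $Y_N=G-2n/A+o(1)$. Shifting $x$ and $y$ by $2n/A$ turns the homogeneous part of $g$ into
$$\tilde g_N(z)=\Big(\frac{A+z}{A-z}\Big)^ne^{-2nz/A},$$
which converges pointwise to $e^{tz^3/3}$.

On the vertical part of $\mathcal C$, where $z=\delta+\mathrm iv$ and $|v|\le2A$, we have
$$\log\Big|\frac{A+z}{A-z}\Big|=\int_{-\delta}^\delta\frac{A+u}{(A+u)^2+v^2}\,du.$$
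Comparing with $v=0$ gives $|\tilde g_N(z)|\le Ce^{-v^2/C}$. On the rays,
$$\log\Big|\frac{A+z}{A-z}\Big|\le\frac{2A\,\mathrm{Re}\,z}{|A-z|^2}\le\frac{\mathrm{Re}\,z}{2A},$$
so that $|\tilde g_N(z)|\le\exp(-3n\,\mathrm{Re}\,z/(2A))$. Since $n/A\asymp N^{2/3}$, the rays are negligible.

Dominated convergence and (A.2) give $\mathbb P(Y_N\le s)^2\to\Phi_t(s)^2$. Since $\Phi_t\ge0$, this completes the proof. ∎

## References

[AOW19] T. Assiotis, N. O'Connell, J. Warren. Interlacing diffusions. *Séminaire de Probabilités L*, 2019.

[BBC20] G. Barraquand, A. Borodin, I. Corwin. Half-space Macdonald processes. *Forum Math. Pi* 8, 2020.

[BBCS18] J. Baik, G. Barraquand, I. Corwin, T. Suidan. Pfaffian Schur processes and last passage percolation in a half-quadrant. *Ann. Probab.* 46, 2018.

[BC23] G. Barraquand, I. Corwin. Stationary measures for the log-gamma polymer and KPZ equation in half-space. *Ann. Probab.* 51, 2023.

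[BCD23] G. Barraquand, I. Corwin, S. Das. KPZ exponents for the half-space log-gamma polymer. arXiv:2310.10019.

[BR01] J. Baik, E. Rains. Algebraic aspects of increasing subsequences. *Duke Math. J.* 109, 2001.

[BSS24] R. Basu, T. Seppäläinen, X. Shen. Temporal correlation in the inverse-gamma polymer. *Comm. Math. Phys.* 405, 2024.

[BW23] G. Barraquand, S. Wang. An identity in distribution between full-space and half-space log-gamma polymers. *IMRN*, 2023.

[Ch26] K. Chen. Half-space polynuclear growth: KPZ universality. arXiv:2611.01475.

[DaZ24] S. Das, W. Zhu. The half-space log-gamma polymer in the bound phase. *Comm. Math. Phys.* 405, 2024.

[DDY26] S. Das, E. Dimitrov, Z. Yang. Pinning in non-critical half-space geometric last passage percolation. arXiv:2603.24616.

[DSY26] E. Dimitrov, C. Serio, Z. Yang. The pinned half-space Airy line ensemble. arXiv:2601.04546.

[DV21] D. Dauvergne, B. Virág. Bulk properties of the Airy line ensemble. *Ann. Probab.* 49, 2021.

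[DW08] A. B. Dieker, J. Warren. Determinantal transition kernels for some interacting particles on the line. *Ann. Inst. H. Poincaré Probab. Statist.* 44, 2008.

[DY25] E. Dimitrov, Z. Yang. Half-space Airy line ensembles. arXiv:2505.01798.

[DZ26] D. Dauvergne, L. Zhang. The directed landscape in half-space. arXiv:2604.10020.

[EJS20] E. Emrah, C. Janjigian, T. Seppäläinen. Right-tail moderate deviations in the exponential last-passage percolation. arXiv:2004.04285.

[FF14] P. Ferrari, R. Frings. Perturbed GUE minor process and Warren's process with drifts. *J. Stat. Phys.* 154, 2014.

[IMS22] T. Imamura, M. Mucciconi, T. Sasamoto. Solvable models in the KPZ class: approach through periodic and free boundary Schur measures. arXiv:2204.08420.

[Sep12] T. Seppäläinen. Scaling for a one-dimensional directed polymer with boundary conditions. *Ann. Probab.* 40, 2012.

[SI04] T. Sasamoto, T. Imamura. Fluctuations of the one-dimensional polynuclear growth model in half-space. *J. Stat. Phys.* 115, 2004.

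[Vir20] B. Virág. The heat and the landscape I. arXiv:2008.07241.

[War07] J. Warren. Dyson's Brownian motions, intertwining and interlacing. *Electron. J. Probab.* 12, 2007.

[Zh26] Xinyi Zhang. Bulk directed landscape convergence and phase transitions in half-space models. arXiv:2602.23549.

[Zha24] Xincheng Zhang. TASEP in half-space. arXiv:2409.09974.

[ZZ26] J. Zeng, Xinyi Zhang. Stationary log-gamma polymer in half-space. arXiv:2602.19500.
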